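\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.9in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\D}{\mathbf{d}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}

\title[Optimal continuity in non-convex domains]{Optimal continuity of the Boltzmann equation with the specular boundary condition in general non-convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions of the Boltzmann equation with specular reflection have been expected to be H\"older continuous in non-convex domains, but this has been proved only in special geometries. We treat all smooth domains whose boundary has no contact of infinite order with a line, in particular all bounded analytic domains, and cylinders over such planar domains. In a bounded domain, every Gaussian-bounded solution with H\"older data is continuous up to the grazing set, with modulus $\exp(-c(\log\log\frac1\delta)^2)$. This modulus is optimal, and H\"older continuity fails already between two eccentric spheres or circular cylinders. Outside a non-trapping obstacle the solution is H\"older continuous. Without the contact condition, smooth data can develop an interior discontinuity. The proof rests on a uniform H\"older estimate for the billiard flow and a quantitative bound for the effect of sticky grazing points.
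\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\textit{The Boltzmann equation} governs the density $F(t,x,v)\ge0$ of a rarefied gas whose particles move along straight lines and undergo binary collisions:
\begin{equation}\label{B}
\p_tF+v\cdot\nabla_xF=Q(F,F),\qquad F(0,x,v)=F_0(x,v),\qquad (x,v)\in U\times\R^3 .
\end{equation}
For hard spheres $Q(F,F)=Q_+(F,F)-\nu[F]F$, where
\[
Q_+(F,G)(v)=\int_{\R^3}\int_{\Sp^2}|(v-u)\cdot\omega|F(u')G(v')\dd\omega\dd u,\qquad
\nu[F](v)=2\pi\int_{\R^3}|v-u|F(u)\dd u,
\]
with $v'=v-((v-u)\cdot\omega)\omega$ and $u'=u+v-v'$. We write $\mu=e^{-|v|^2/2}$ for the Maxwellian. Particles bounce elastically at the wall, which is \textit{the specular reflection boundary condition}
\begin{equation}\label{spec}
F(t,x,v)=F(t,x,R_xv),\qquad R_xv=v-2(\n(x)\cdot v)\n(x),\qquad x\in\p U,
\end{equation}
where $\n$ is the outward unit normal.

In strictly convex domains this problem is well understood. Guo \cite{Guo} proved stability of $\mu$ and continuity away from the grazing set $\{\n\cdot v=0\}$ for analytic boundaries. Kim and Lee \cite{KL1} removed analyticity from the stability theorem, and weighted $C^1$ estimates were obtained in \cite{GKTT}. In a non-convex domain, grazing trajectories enter the interior. Kim \cite{Kim} showed that they carry discontinuities under the in-flow, diffuse and bounce-back conditions. Under \eqref{spec}, global bounded solutions were constructed by Kim and Lee \cite{KL2} in cylinders with analytic non-convex cross section, and by Ko, Kim and Lee \cite{KKL} in toroidal domains.

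In the introduction of \cite{KL2}, Kim and Lee predicted that in a non-convex domain the solution is of class $C^{0,\alpha}$ but not $C^1$. H\"older estimates have since been proved in two geometries. Outside a uniformly convex obstacle, Kim and Lee \cite{KL3} obtained $C^{0,\frac12-}$, and An and Lee \cite{AL2} reached the optimal exponent $\frac12$. There each trajectory bounces at most once. An and Lee \cite{AL1} also treated concentric cylinders, where the billiard is explicit. To our knowledge, no continuity theorem has been available in a general non-convex domain, or even in the general cylinders of \cite{KL2}. In such a domain a trajectory can graze repeatedly, cross inflection points, and bounce arbitrarily often in a short time.

In this paper we answer the regularity question for the following class.

\begin{definition}\label{def:dom}
Let $d\in\{2,3\}$, and let $\Om\subset\R^d$ be a connected open set with compact $C^\infty$ boundary. Put $U=\Om$ if $d=3$, and $U=\Om\times\mathbb T$ if $d=2$.
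\begin{itemize}
\item[1.] $\Om$ is of \emph{finite type} if no straight line in $\R^d$ has contact of infinite order with $\p\Om$.
\item[2.] $\Om$ is \emph{non-trapping} if it is unbounded and there is $L_0$ such that, on every billiard path with finitely many bounces, all transversal, the length between the first and the last bounce is at most $L_0$.
\end{itemize}
\end{definition}

A compact analytic boundary is of finite type, since a line with infinite contact would lie in it entirely. Thus every bounded analytic domain of $\R^3$ and every cylinder of \cite{KL2} is covered. The exterior of a star-shaped obstacle is non-trapping, because $x\cdot v$ grows at rate $|v|^2$ in flight and does not decrease at a bounce.

We consider mild solutions (see Section \ref{sec:coll}) on $[0,T]$ which, for some $A,\theta>0$, satisfy
\begin{equation}\label{gauss}
0\le F(t,x,v)\le Ae^{-\theta|v|^2}.
\end{equation}
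No smallness is assumed. Such a solution exists for a short time whenever $F_0$ has a Gaussian bound, and the global solutions of \cite{KL2} are of this kind.

\begin{theorem}\label{thm1}
Let $\Om$ be of finite type, and either bounded or non-trapping. Let $F_0\in C^{0,\beta_0}(\overline U\times\R^3)$, $\beta_0>0$, satisfy \eqref{spec}, and let $F$ be a solution satisfying \eqref{gauss}. Then $F$ is continuous on $[0,T]\times\overline U\times\R^3$. Moreover, if $|(t,x,v)-(\tilde t,\tilde x,\tilde v)|\le\delta<\frac13$, then
\[
|F(t,x,v)-F(\tilde t,\tilde x,\tilde v)|\le
\begin{cases}
C\exp\big(-c(\log\log\frac1\delta)^2\big)&\text{if $\Om$ is bounded},\\
C\delta^{\alpha_0}&\text{if $\Om$ is non-trapping}.
\end{cases}
\]
Here $\alpha_0>0$ depends only on $\Om$ and $\beta_0$, while $C,c>0$ depend also on $A,\theta,T$ and the H\"older norm of $F_0$.
\end{theorem}

The first modulus is weaker than every power of $\delta$, and only its constants can be improved. In particular, the H\"older prediction of \cite{KL2} is false in the class of domains considered there.

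\begin{theorem}\label{thm2}
Let $\Om$ be the open unit ball of $\R^d$ minus a closed ball which lies inside it and does not contain the origin. Let $M\in\mathbb N$ and $\e>0$. There is $F_0=\mu+\sqrt\mu f_0\ge0$, with $f_0\in C^M$ vanishing near $\p U$ and $\sum_{|j|\le M}\|e^{|v|^2}\p^j_{x,v}f_0\|_\infty\le\e$, whose solution satisfies \eqref{gauss} on an interval $[0,T]$ and has the following properties for almost every $t\in(0,T)$.
\begin{itemize}
\item[(i)] For all small $\delta$,
\[
\sup_{|(x,v)-(\tilde x,\tilde v)|\le\delta}|F(t,x,v)-F(t,\tilde x,\tilde v)|\ge\exp\big(-C_t(\log\log\tfrac1\delta)^2\big).
\]
\item[(ii)] For every integer $k\ge1$ there is a point of $U\times\{|v|=k\}$ near which $F(t)$ is not $C^{0,\alpha}$ for any $\alpha>C_{\Om,M}2^{-kt/4}$.
\end{itemize}
Hence $F(t)\notin C^{0,\alpha}_{\rm loc}(U\times\R^3)$ for every $\alpha>0$. If $d=2$, one can take $T=\infty$.
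\end{theorem}

The finite type condition cannot be dropped, even for continuity in the interior.

\begin{theorem}\label{thm3}
There is a bounded $C^\infty$ domain $\Om\subset\R^2$, and there are arbitrarily small $\psi\in C_c^\infty(U\times\R^3)$, such that the solution with $F_0=\mu+\psi$ has no continuous representative near some point of $(0,T)\times U\times\R^3$.
\end{theorem}

We do not optimize $\alpha_0$, and we do not decide whether the macroscopic fields are H\"older continuous in bounded analytic domains. We now describe the three main parts of the proof.

\subsection{Uniform number of free and creeping intervals}
The number of bounces in a given length is unbounded, and a continuity estimate does not allow us to remove the trajectories on which it is large. We count another quantity.

\vspace{2pt}
\noindent\textit{\textbf{Simple version of Lemma \ref{lem:dec}.} A trajectory of unit length splits into boundedly many pieces. Each piece is either straight or creeps along the wall. On a creeping piece, the largest angle of a bounce is at most a constant times the square root of the smallest.}
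\vspace{2pt}

The distance to the wall, the normal velocity, the normal curvature and its derivatives solve a chain of differential equations with lower triangular errors. A change of unknowns, in the spirit of P\'olya's factorization \cite{Pol}, removes these errors, and Rolle's theorem then counts the pieces. On a creeping piece the derivative of the flow is polynomial in the inverse angle, as is known for strictly convex domains \cite{GKTT}. It follows that the billiard flow is uniformly H\"older continuous (Proposition \ref{prop:flow}). Continuity of this flow is due to Melrose and Sj\"ostrand \cite{MS}, and Stoyanov \cite{St} proved a H\"older estimate about each fixed trajectory. We need constants independent of the trajectory, and our proof does not use these results.

\subsection{Sticky grazing and Duhamel iteration}
Each collision starts a new trajectory. If each of them reduced the H\"older exponent, neither bound of Theorem \ref{thm1} would follow. We want the new trajectory to stay away from grazing for most new velocities. As observed in \cite{KL2}, this fails at \emph{sticky grazing points}, from which an open set of directions leads to grazing. In \cite{KL2} finitely many such points are removed from the time integral. We prove a quantitative version of this idea which also holds in three dimensions.

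\vspace{2pt}
\noindent\textit{\textbf{Simple version of Proposition \ref{prop:sticky}.} Start at any point, fly in a random direction for a random length, and choose a new random direction. The new trajectory comes within $\e$ of grazing, in unit length, with probability $O(\e^\gamma)$.}
\vspace{2pt}

The bad lines behave like a set of codimension one, while the end point of the first flight is spread over a set of dimension greater than one. An $L^2$ estimate for tubes, as in C\'ordoba's work \cite{Cor}, turns this gap into a power of $\e$. As a result, the exponent is reduced only $O(N)$ times along a typical chain of collisions with speeds at most $N$. We obtain
\[
|F(t,z)-F(t,\tilde z)|\lesssim e^{CN}|z-\tilde z|^{\exp(-CN)}+e^{-cN^2},
\]
and choose $N$ of order $\log\log\frac1\delta$. Without trapping, the exponent does not depend on $N$.

\subsection{Periodic grazing}
A line which enters an obstacle to depth $I$ is deflected by an angle of order $\sqrt I$. This square root is familiar from impact oscillators \cite{Nor}. In the domain of Theorem \ref{thm2}, a diameter is a periodic orbit which grazes the inner ball, and the square roots compose. Some trajectories therefore approach this orbit at a doubly exponential rate. We transfer this to \eqref{B} by perturbations supported in thin shells of speeds, for which the collision terms are negligible.

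\section{Domain and notations}

\subsection{Notations for trajectory}
We write $\underline x,\underline v\in\R^d$ for the first $d$ components of $x,v$. The axial motion in a cylinder is free, so we first study the billiard in $\Om$ at unit speed. For $z=(x,\omega)\in\overline\Om\times\Sp^{d-1}$ its trajectory is $\Phi_tz=(X(t;z),V(t;z))$. The \emph{angle} of a bounce is the number $|\n\cdot V|$. A trajectory is \emph{regular} on a compact interval if it meets $\p\Om$ finitely often there, always with positive angle. This is an open condition on $z$. Almost every trajectory is regular on all compact intervals, and $\Phi_t$ preserves $\dd x\dd\omega$ \cite[Chapter 6]{CFS}.

Extend $\n$ to a smooth compactly supported field. Then $V\cdot\n(X)$ has bounded derivative in flight, and drops by twice the angle at each bounce. Hence
\begin{equation}\label{TV}
\text{the total variation of $V$ on an interval of length $L$ is at most }C(1+L).
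\end{equation}

Let $\D(z,\tilde z)$ be the infimum of the lengths of paths from $z$ to $\tilde z$ in the phase space, where jumps from $(x,\omega)$ to $(x,R_x\omega)$, $x\in\p\Om$, are allowed at no cost. Then $\D(z,\tilde z)\lesssim|z-\tilde z|$ and
\begin{equation}\label{time}
\D(\Phi_tz,\Phi_sz)\le|t-s|.
\end{equation}
We use the same symbols $\Phi,X,V,\D$ on $\overline U\times\R^3$.

\subsection{Coordinates near the boundary}
Let $y=\operatorname{dist}(x,\p\Om)$. For $y<2y_0$, with $y_0$ small, write $x=p-y\n(p)$, $p\in\p\Om$. Let $\zeta$ be the momentum conjugate to $p$, and put $w=(p,\zeta)\in T^*\p\Om\subset\R^{2d}$. Free motion has the Hamiltonian $\frac12(\dot y^2+|\zeta|_y^2)$, where $|\cdot|_y$ comes from the metric of the level set of $y$. So between bounces
\begin{equation}\label{ode}
\ddot y=a(y,w),\qquad\dot w=W(y,w),
\end{equation}
with $a$ and $W$ smooth. At a bounce $w$ is continuous and $\dot y$ changes sign. We measure the distance to grazing by
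\[
h=\min\{y+\dot y^2,\ y_0\}.
\]
The functions $y,|\dot y|,w$ are invariant under reflection, so they are Lipschitz for $\D$ near the wall. Consequently, if $\D(z,\tilde z)\le\delta\ll1$, then
\begin{equation}\label{alt}
|z-\tilde z|\lesssim\delta,\quad\text{or}\quad|z-(p,u)|+|(p,R_pu)-\tilde z|\lesssim\delta\ \text{ for some boundary point }(p,u).
\end{equation}
On $\overline U\times\R^3$ the same holds with $\langle v\rangle\delta$ on the right, where $\langle v\rangle=\sqrt{1+|v|^2}$. Since $a$ is bounded, there is also $C_1$ such that
\begin{equation}\label{near}
\begin{gathered}
\text{if $\dot y^2>C_1y$, there is a bounce within time $2y/|\dot y|$, with angle in $[\tfrac12|\dot y|,2|\dot y|]$,}\\
\text{and it lies in the future when $\dot y<0$.}
\end{gathered}
\end{equation}

Put $a_0=a(0,\cdot)$, $W_0=W(0,\cdot)$ and $a_{j+1}=W_0\cdot\nabla_wa_j$. If $\Om$ is of finite type, there are $m_0$ and $c>0$ such that
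\begin{equation}\label{type}
\max_{0\le j\le m_0}|a_j(w)|\ge c\qquad\text{for }\tfrac12\le|\zeta|\le2.
\end{equation}
Indeed, suppose that all $a_j$ vanish at $w_0$, and consider the tangent line with $w(0)=w_0$, using the signed distance $y$. If $y=O(t^k)$, then $w(t)-e^{tW_0}w_0=O(t^{k+1})$, so $\ddot y=O(t^k)$ and $y=O(t^{k+2})$. Thus the line has infinite contact, which is excluded. Compactness now gives \eqref{type}.

\subsection{Collision operator and mild solutions}\label{sec:coll}
A solution of \eqref{B}, \eqref{spec} is a function satisfying, almost everywhere,
\begin{equation}\label{mild}
F(t,z)=F_0(\Phi_{-t}z)+\int_0^tQ(F,F)(s,\Phi_{s-t}z)\dd s.
\end{equation}
Let $0\le F_0\le Ae^{-\theta|v|^2}$. The flow preserves $|v|$, and $\int_0^t\langle v\rangle e^{-\lambda(t-s)\langle v\rangle^2}\dd s\le1/\lambda$. So, for $\lambda=\lambda(A,\theta)$ large and $t\le\theta/(2\lambda)$, the right side of \eqref{mild} is a contraction on a ball for the norm $\sup e^{(\theta-\lambda t)\langle v\rangle^2}|F|$. This gives local existence and uniqueness in every smooth domain. Nonnegativity follows from the usual iteration with the loss term treated implicitly, as in \cite{KS}.

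Put $\varpi(v)=e^{-\theta|v|^2/2}$ and
\[
\kk(v,u)=c_\theta\Big(\frac{e^{-\theta|u-v|^2/4}}{|u-v|}+e^{-\theta|u|^2/4}\Big),\qquad\text{normalized by}\quad\int_{\R^3}\kk(v,u)\dd u=1 .
\]
Note that $\sup_v\|\kk(v,\cdot)\|_{L^2}<\infty$.

\begin{lemma}\label{lem:Q}
Let $|F(v)|\le Ae^{-\theta|v|^2}$ and $\big||v|-|\tilde v|\big|\le1$. Then
\begin{align}
|Q_+(F,G)(v)|+|F(\tilde v)\nu[G](v)|&\lesssim\varpi(v)\int_{\R^3}\kk(v,u)\frac{|G(u)|}{\varpi(u)}\dd u,\label{Q1}\\
|Q_+(F,F)(v)-Q_+(F,F)(\tilde v)|+|F(\tilde v)|\,|\nu[F](v)-\nu[F](\tilde v)|&\lesssim\varpi(v)|v-\tilde v|^{1/24}.\label{Q2}
\end{align}
Moreover $Q_+(F,G)=Q_+(G,F)$.
\end{lemma}

\begin{proof}
Write $u=v+r\omega+b$ with $b\perp\omega$. This gives Carleman's formula
\[
Q_+(F,G)(v)=2\int_{\R^3}\frac{G(v+e)}{|e|}\int_{e^\perp}F(v+b)\dd b\dd e=2\int_{\Sp^2}(\mathcal A_vG)\,\mathcal F(\mathcal A_vF)\dd\omega .
\]
Here $\mathcal A_vG(\omega)=\int_0^\infty G(v+r\omega)r\dd r$, and $\mathcal F$ is integration over the great circle orthogonal to $\omega$. Symmetry of $Q_+$ follows because $\mathcal F$ is self-adjoint. For $b\perp e$ we have $\varpi(v+e)\varpi(v+b)=\varpi(v)\varpi(v+b+e)$, and $\int_{e^\perp}\varpi(v+b)\varpi(v+b+e)\dd b\lesssim e^{-\theta|e|^2/4}$. This bounds $Q_+$ in \eqref{Q1}. The terms with $\nu$ in both estimates are immediate.

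The rest is a form of the smoothing property of $Q_+$ found by Lions \cite{Li}. On spherical harmonics of degree $l$, the Funk transform $\mathcal F$ has eigenvalue $2\pi P_l(0)=O((1+l)^{-1/2})$, so it maps $L^2$ to $H^{1/2}$. We have $\|\mathcal A_vF\|_{L^2}\lesssim\langle v\rangle$. Also
\[
\int_{\Sp^2}\phi\,\mathcal A_vF\dd\omega=\int_{\R^3}\phi\Big(\frac{u-v}{|u-v|}\Big)\frac{F(u)}{|u-v|}\dd u
\]
is Lipschitz in $v$, with constant $C\|\phi\|_{C^1}\lesssim\|\phi\|_{H^3}$. By interpolation $\|\mathcal A_vF-\mathcal A_{\tilde v}F\|_{H^{-1/2}}\lesssim\langle v\rangle|v-\tilde v|^{1/6}$. So the first difference in \eqref{Q2} is $O(\langle v\rangle^2|v-\tilde v|^{1/6})$. It is also $O(e^{-0.9\theta|v|^2})$. We combine these two bounds with powers $\frac14$ and $\frac34$.
\end{proof}

\section{H\"older estimate for trajectories}

In this section $\Om$ is of finite type, and either bounded or non-trapping. A number $R$ is \emph{admissible} if $R=2$ in the bounded case, and if $R\ge2$ in the non-trapping case. All constants depend only on $\Om$, and $t_*\ll y_0$ is a small such constant.

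\subsection{Decomposition of a trajectory}

\begin{definition}\label{def:creep}
Consider a regular trajectory. A compact time interval $J$ is \emph{free} if there is no bounce in its interior. It is \emph{creeping} if $|J|\le t_*$ and there are a bounce in $J$, of angle $\eta$, and a time $t_0\notin J$, such that the functions
\[
\sigma=|t-t_0|,\qquad g=-a(y,w),\qquad E=\tfrac12\dot y^2+gy
\]
satisfy on $J$
\begin{gather}
y+|\dot y|\lesssim g,\qquad|a_1(w)|\lesssim g/\sigma,\qquad|a_2(w)|\lesssim g/\sigma^2,\label{cr1}\\
\eta\lesssim\sigma\le1,\qquad\eta\lesssim g,\qquad\eta^2\lesssim E\lesssim h\lesssim\eta.\label{cr2}
\end{gather}
\end{definition}

\begin{lemma}\label{lem:dec}
There is $N_0$ with the following property. If $R$ is admissible and a trajectory is regular on an interval of length at most $2R$, then this interval splits into at most $N_0$ free or creeping intervals.
\end{lemma}

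\begin{proof}
The parts before the first bounce and after the last bounce are free. So it is enough to treat an interval $I$ of length at most $t_*$ which contains a bounce. If this bounce has angle at least $\frac12$, it is the only one. Otherwise \eqref{type} gives $m\le m_0$ with $|a_m(w)|\ge c/2$ on $I$.

\textit{Step 1. An exact chain.} Let $s(t)=\pm1$ change sign at each bounce, and put
\[
Y=(Y_0,\dots,Y_{m+2})=(sy,\ s\dot y,\ a_0(w),\dots,a_m(w)).
\]
This vector is Lipschitz in time. By \eqref{ode},
\[
\dot Y_0=Y_1,\quad\dot Y_1=sY_2+O(|Y_0|),\quad\dot Y_i=Y_{i+1}+O(|Y_0|)\ \ (2\le i\le m+1),\quad\dot Y_{m+2}=O(|Y_{m+2}|).
\]
Thus $\dot Y=(\mathsf N+\mathsf L)Y$. Here $\mathsf L(t)$ is bounded, measurable and lower triangular. The matrix $\mathsf N$ has only superdiagonal entries $n_i$, with $n_1=s$ and $n_i=1$ otherwise.

For a lower triangular matrix $\mathsf T$ near the identity, let $\mathsf N_{\mathsf T}$ have only the superdiagonal entries $\kappa_in_i$, where $\kappa_i=\mathsf T_{ii}/\mathsf T_{i+1,i+1}$. Then $\mathsf N_{\mathsf T}\mathsf T-\mathsf T\mathsf N$ is lower triangular. So the equation
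\[
\dot{\mathsf T}=\mathsf N_{\mathsf T}\mathsf T-\mathsf T(\mathsf N+\mathsf L),\qquad\mathsf T(\min I)=\mathrm{Id},
\]
has a lower triangular Lipschitz solution $\mathsf T=\mathrm{Id}+O(t_*)$ on $I$. The vector $Z=\mathsf TY$ solves
\begin{equation}\label{chain}
\dot Z_0=\kappa_0Z_1,\qquad\dot Z_1=s\kappa_1Z_2,\qquad\dot Z_i=\kappa_iZ_{i+1}\ \ (2\le i\le m+1),\qquad\dot Z_{m+2}=0,
\end{equation}
where $\kappa_i=1+O(t_*)$, $\dot\kappa_i=O(1)$ and $|Z_0|=sZ_0$. Since $Z_{m+2}\ne0$, Rolle's theorem shows that $Z_2,\dots,Z_{m+2}$ have at most $m$ zeros each. Cut $I$ at all these zeros. In the interior of each piece, $Z_2$ is monotone and has a fixed sign.

Suppose $Z_2>0$ on a piece. After a bounce, $sZ_1$ is positive and increasing, so there is no further bounce. Such a piece consists of at most two free intervals.

\textit{Step 2. Pieces with $Z_2<0$.} Reversing time if necessary, assume that $|Z_2|$ is nondecreasing. Let $t_0$ be the left end of the piece. We may assume that there are at least three bounces. Let $J=[t_1,t_2]$ run from the second bounce to the last, and let $\eta$ be the angle at $t_1$. The rest of the piece consists of at most three free intervals. We show that $J$ is creeping.

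The function $Z_1$ vanishes between the first two bounces, and $Z_0(t_1)=0$. Hence \eqref{chain} gives $|Z_1|\lesssim\sigma|Z_2|$ and $|Z_0|\lesssim\sigma^2|Z_2|$ on $J$. Since $Y=\mathsf T^{-1}Z$,
\begin{equation}\label{gZ}
g=(1+O(t_*))|Z_2|,\qquad|\dot y|\lesssim\sigma g,\qquad y\lesssim\sigma^2g.
\end{equation}
Evaluating at $t_1$ and using monotonicity, we get $\eta\lesssim\sigma$ and $\eta\lesssim g$ on $J$.

Fix $t\in J$ and let $H=\max_{0\le j\le m}\sigma^j|Z_{2+j}(t)|$. By \eqref{chain}, for $0\le r\le1$,
\[
Z_2(t-r\sigma)=\sum_{j=0}^m\frac{(-r)^j}{j!}\sigma^jZ_{2+j}(t)+O(t_*H).
\]
All norms on polynomials of degree at most $m$ are equivalent. So, for $t_*$ small, $H\lesssim\sup_{[t_0,t]}|Z_2|=|Z_2(t)|$. It follows that $|a_j|\lesssim g/\sigma^j$ for $j\le m$. For $m<j\le2$ the same bound holds, because $|a_j|\lesssim1\lesssim|a_m|$. This proves \eqref{cr1}.

Finally put $G=\kappa_1|Z_2|/\kappa_0$ and $e=\frac12Z_1^2+G|Z_0|$. By \eqref{gZ}, $G$ is comparable to $g$, and $e$ to $E$. We have $\dot G\ge-CG$, and \eqref{chain} gives
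\[
\dot e=\dot G|Z_0|\ge-Ce,\qquad\frac{\mathrm d}{\mathrm dt}\frac eG=-\frac{\dot GZ_1^2}{2G^2}\le C\frac eG .
\]
Thus $e\gtrsim\eta^2$ and $e/G\lesssim\eta^2/G(t_1)\lesssim\eta$ on $J$. Since $E\lesssim h\lesssim e/G$, we obtain \eqref{cr2}.
\end{proof}

\subsection{Transversal trajectories}

\begin{lemma}\label{lem:der}
Let $R$ be admissible and $t\le R$. If a trajectory is regular on $[0,t]$, and all its angles there are at least $\eta\in(0,1]$, then every infinitesimal variation of it grows on $[0,t]$ by a factor of at most $(R/\eta)^C$.
\end{lemma}

\begin{proof}
Let $(\xi,q)$ be the variation of $(y,w)$. Between bounces,
\[
\ddot\xi=a_y\xi+a_wq,\qquad\dot q=W_y\xi+W_wq.
\]
At a bounce $q$ is continuous, and
\begin{equation}\label{jump}
\xi^+=-\xi^-,\qquad\dot\xi^+=-\dot\xi^-+2a\,\xi^-/\dot y^- .
\end{equation}
A single bounce therefore costs a factor $C/\eta$, and a free interval costs $CR$. By Lemma \ref{lem:dec}, it remains to treat a creeping interval.

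On such an interval define $\tau,\beta$ by
\[
\xi=\tau\dot y+2\beta y,\qquad\dot\xi=-\tau g+\beta\dot y .
\]
This system has determinant $2E>0$. By \eqref{jump}, both $\tau$ and $\beta$ are continuous at bounces. Put $b=a_wW$ and $P=a_wq-\tau b$. We differentiate the two relations and use $\dot g=-a_y\dot y-b$. This gives
\[
(\dot\tau+\beta)\dot y+2\dot\beta y=0,\qquad-(\dot\tau+\beta)g+\dot\beta\dot y=P+2\beta a_yy,
\]
that is,
\begin{equation}\label{tb}
\dot\beta=\frac{\dot y}{2E}(P+2\beta a_yy),\qquad\dot\tau=-\beta-\frac yE(P+2\beta a_yy).
\end{equation}
We have $b=a_1+O(y)$, $\dot b=a_2+O(y+|\dot y|)$ and $\dot E=\dot gy$. Hence \eqref{cr1} implies
\[
|b|+|\dot g|\lesssim g/\sigma,\qquad|\dot b|\lesssim g/\sigma^2,\qquad|\dot E|\lesssim E/\sigma,\qquad y/E\le1/g .
\]
Put $\Lambda=|\beta|+|\tau|/\sigma+|q|/g$. We obtain, in this order,
\[
|P|\lesssim g\Lambda,\qquad|\dot\tau|\lesssim\Lambda,\qquad|\dot q|\lesssim g\Lambda,\qquad|\dot P|\lesssim g\Lambda/\sigma .
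\]
The only large term in \eqref{tb} is $\dot yP/(2E)$. We remove it by passing to the continuous function $\hat\beta=\beta-yP/(2E)$, which satisfies
\[
\frac{\mathrm d\hat\beta}{\mathrm dt}=\frac{\beta a_yy\dot y}{E}-y\frac{\mathrm d}{\mathrm dt}\frac P{2E}=O(\Lambda/\sigma).
\]
Since $|\hat\beta-\beta|\lesssim|\tau|/\sigma+|q|/g$, the function $\hat\Lambda=|\hat\beta|+|\tau|/\sigma+|q|/g$ is comparable to $\Lambda$. It satisfies $|\frac{\mathrm d}{\mathrm dt}\hat\Lambda|\lesssim\hat\Lambda/\sigma$. By \eqref{cr2}, it changes by a factor of at most $C\eta^{-C}$. Again by \eqref{cr2}, passing between $\hat\Lambda$ and $|\xi|+|\dot\xi|+|q|$ costs at most $C\eta^{-C}$.
\end{proof}

\begin{lemma}\label{lem:lip}
There is $C_0$ with the following property. Let $R$ be admissible, $t\le R$, $0<\rho\le\eta\le y_0$ and $K_0=(R/\eta)^{C_0}$. Suppose that the trajectory of $z$ is regular on $[0,t]$, and that at each time in $[0,t]$
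\begin{equation}\label{trans}
y\ge\rho\quad\text{or}\quad|\dot y|\ge\eta.
\end{equation}
If $\D(z,\tilde z)\le\rho/K_0$, then the trajectory of $\tilde z$ is regular on $[0,t]$, and $\D(\Phi_sz,\Phi_s\tilde z)\le K_0\D(z,\tilde z)$ for $0\le s\le t$.
\end{lemma}

\begin{proof}
Join $z$ to $\tilde z$ by a path $z_\lambda$ of length at most $2\D(z,\tilde z)$. Suppose that for $\lambda<\lambda_1$ the trajectory of $z_\lambda$ is regular, with angles greater than $\eta/2$. Integrating Lemma \ref{lem:der} along the path gives $\D(\Phi_sz,\Phi_sz_\lambda)\le2(2R/\eta)^C\D(z,\tilde z)$ for these $\lambda$. If $C_0$ is large, these trajectories then satisfy \eqref{trans} with $\frac34\rho$ and $\frac34\eta$. This condition keeps the bounces a time $c\eta$ apart, and it passes to the limit $\lambda=\lambda_1$. Regularity with angles greater than $\eta/2$ then holds slightly beyond $\lambda_1$. So it holds on the whole path.
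\end{proof}

\subsection{General trajectories}

\begin{proposition}\label{prop:flow}
There is $\alpha\in(0,\frac12]$ such that, for admissible $R$, $|t|\le R$, and any two regular trajectories,
\begin{equation}\label{holder}
\min\{1,\D(\Phi_tz,\Phi_t\tilde z)\}\le R^C\,\D(z,\tilde z)^\alpha .
\end{equation}
\end{proposition}

\begin{proof}
By reversibility we may take $t>0$. Take the common refinement of the two decompositions of Lemma \ref{lem:dec}. It has at most $2N_0$ pieces. So it is enough to show that a distance $\delta\ll1$ at the left end of a piece $J$ stays below $CR\delta^c$ on $J$.

\textit{Case 1. Both trajectories are free on $J$.} If their directions differ by at most $C\sqrt\delta$, the claim is clear. Otherwise, for $C$ large, \eqref{alt} shows that one of them starts with $y\lesssim\delta$ and $-\dot y\gg\sqrt\delta$. By \eqref{near}, $|J|\lesssim\sqrt\delta$, and \eqref{time} proves the claim.

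In the remaining cases we may assume that $J$ lies in a creeping interval of the first trajectory. Let $\rho$ be the minimum of $h$ along it on $J$, and fix a small $\epsilon>0$.

\textit{Case 2. $\rho\ge\delta^\epsilon$.} Condition \eqref{trans} holds with both parameters equal to $\rho/2$. We apply Lemma \ref{lem:lip} with $R=2$. If $\epsilon$ is small enough, the distance stays below $\sqrt\delta$.

\textit{Case 3. $\rho<\delta^\epsilon$.} Put $\lambda=\delta^{\epsilon/4}$. By \eqref{cr2}, $h\lesssim\lambda^2$ on $J$. So the second trajectory starts with $\tilde h\lesssim\lambda^2$.

If it is also creeping, then \eqref{cr2} gives $\tilde h\lesssim\lambda$ on $J$. Gronwall's inequality in \eqref{ode} then gives $|w-\tilde w|\lesssim\lambda$.

If it is free, we use $a(y,w)<0$ to get
\[
\ddot{\tilde y}\le C(y+\tilde y+|w-\tilde w|),\qquad|\dot w-\dot{\tilde w}|\le C(y+\tilde y+|w-\tilde w|).
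\]
Gronwall's inequality shows that $\tilde y+\max\{\dot{\tilde y},0\}+|w-\tilde w|\lesssim\lambda$. Now $0\le\tilde y\lesssim\lambda$, $|\ddot{\tilde y}|\lesssim1$, and $|\dot{\tilde y}|\lesssim\lambda$ initially. Hence $|\dot{\tilde y}|\lesssim\sqrt\lambda$ on $J$.

In both situations $y,\tilde y,\dot y,\dot{\tilde y}$ and $w-\tilde w$ are $O(\sqrt\lambda)$, and so is the distance.
\end{proof}

By density, $\Phi$ extends to a continuous flow on the phase space with $(x,\omega)$ and $(x,R_x\omega)$ identified at the wall. The estimates \eqref{TV}, \eqref{time} and \eqref{holder} pass to the limit. A limit trajectory along which $h>0$ is regular.

We record the corresponding estimate on $\overline U\times\R^3$. Let $N\ge2$, $|v|\le N$, $|z-\tilde z|\le\delta\le1$, $|t|\le T$, and $\ell=|\underline v||t|$. Then
\begin{equation}\label{full}
\min\{1,\D(\Phi_tz,\Phi_t\tilde z)\}\le C_TN^C\delta^{\alpha(\ell)},\qquad
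\alpha(\ell)=\begin{cases}\alpha^{2+\ell}&\text{if $\Om$ is bounded},\\ \alpha^2&\text{if $\Om$ is non-trapping}.\end{cases}
\end{equation}
This is trivial if $|\underline v|\le2\sqrt\delta$. Otherwise the two directions in $\R^d$ differ by $O(\sqrt\delta)$, and the two lengths differ by at most $T\delta$. We then use \eqref{time} and \eqref{holder}. In the bounded case we iterate \eqref{holder} at most $1+\ell$ times. The constant stays bounded under this iteration because $\alpha\le\frac12$.

\subsection{Sticky grazing set}

Define $h_R(z)=\min_{0\le t\le R}h(\Phi_tz)$ on $\overline\Om\times\Sp^{d-1}$.

\begin{proposition}\label{prop:sticky}
There is $\gamma>0$ such that, for every admissible $R$, every $x_0\in\overline\Om$ and $0<\e<1$,
\[
\Big|\Big\{(\omega_0,\ell,\omega)\in\Sp^{d-1}\times[0,R]\times\Sp^{d-1}:\ h_R\big(X(\ell;x_0,\omega_0),\omega\big)<\e\Big\}\Big|\le R^C\e^\gamma .
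\]
\end{proposition}

\begin{proof}
The left side is lower semicontinuous in $x_0$, so we may discard a null set of $x_0$. Since the flow preserves measure, we may then assume that the trajectories of $(x_0,\omega_0)$ and $(X(\ell;x_0,\omega_0),\omega)$ are regular for almost all $(\omega_0,\ell,\omega)$. Let $\m$ be the image of $\dd\omega_0\dd\ell$ under $X(\ell;x_0,\omega_0)$. We must estimate the $\m\otimes\mathrm d\omega$ measure of $\{h_R<\e\}$.

\textit{Step 1. The first flight spreads out.} We claim that
\begin{equation}\label{spread}
\m\otimes\m\{|x-\tilde x|\le r\}\le R^Cr^{1+\alpha/5},\qquad0<r<1 .
\end{equation}
Let $0<\vartheta\le1$. By \eqref{TV}, an interval of length $O(R)$ splits into $O(R/\vartheta)$ intervals inside which $V$ oscillates by at most $\vartheta/10$. The case $\vartheta=1$ shows that
\begin{equation}\label{ball}
\text{the times spent in a ball of radius $r$ lie in $O(R)$ intervals of length $O(r)$.}
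\end{equation}
Now take $\vartheta=r^{1/5}$, and let $(X,V)$ and $(\tilde X,\tilde V)$ start from $(x_0,\omega_0)$ and $(x_0,\tilde\omega_0)$. We estimate the measure of the set of $(\ell,\tilde\ell)\in[0,R]^2$ with $|X(\ell)-\tilde X(\tilde\ell)|\le r$.

Suppose first that $\min_\pm|V(\ell)\pm\tilde V(\tilde\ell)|\ge\vartheta$ at all such pairs. Consider a product of two subintervals which contains such a pair. On it, the map $(\ell,\tilde\ell)\mapsto X(\ell)-\tilde X(\tilde\ell)$ multiplies distances by at least $c\vartheta$. So the measure is $O((R/\vartheta)^2(r/\vartheta)^2)=O(R^2r^{6/5})$.

Suppose next that some pair is closer to parallel. We flow back by $\tilde\ell$ and use \eqref{holder}. Then $(x_0,\tilde\omega_0)$ lies within $\D$-distance $\vartheta_1=R^C\vartheta^\alpha$ of a point $(X(s),\pm V(s))$ with $|s|\le2R$. By \eqref{ball}, the possible $s$ lie in $O(R)$ intervals of length $O(\vartheta_1)$. By \eqref{time} and \eqref{alt}, for fixed $\omega_0$ the direction $\tilde\omega_0$ lies in $O(R)$ caps of radius $O(\vartheta_1)$. For each such direction, \eqref{ball} bounds the measure of the pairs by $O(R^2r)$. The total is at most $R^Cr\vartheta^\alpha$, and \eqref{spread} follows.

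Summing over dyadic $r$, we get, for $d=2,3$ and $0<\rho<1$,
\begin{equation}\label{energy}
\iint(\rho+|x-\tilde x|)^{1-d}\dd\m(x)\dd\m(\tilde x)\le R^C\rho^{\alpha/5-1}.
\end{equation}

\textit{Step 2. A gap in the angles.} Let $n=4N_0+5$, and let $K$ be a large constant to be fixed later. The exponents $C$ in the estimates of Steps 2 and 3 do not depend on $K$. Define $\eta_1>\dots>\eta_{n+1}=\e$ by $\eta_{i+1}=\eta_i^K$, and put $\gamma=K^{-n}$, so that $\eta_1=\e^\gamma$. We may assume that $R\eta_1$ is smaller than any given constant, since otherwise the proposition is trivial.

By Lemma \ref{lem:dec} and \eqref{cr2}, the angles of a regular trajectory on $[-1,R+1]$ lie in at most $2N_0+1$ intervals of the form $[\lambda,C\sqrt\lambda]$. Each of these meets at most two of the intervals $[\sqrt{\eta_{i+1}},2\eta_i]$. So for each regular $z=(x,\omega)$ there is $i\le n$ such that, with $\eta=\eta_i$ and $\rho=\eta_{i+1}$,
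\begin{equation}\label{gap}
\text{no angle on $[-1,R+1]$ lies in }[\sqrt\rho,2\eta],\qquad\text{and}\qquad y(x)\notin[\rho,\eta].
\end{equation}
Fix $i$, and let $\mathfrak G$ be the set of regular $z$ which satisfy \eqref{gap} and $h_R(z)<\e$. It is enough to show that $\mathfrak G$ has measure $O(R\eta)$.

We first claim that
\begin{equation}\label{thick}
z\in\mathfrak G,\quad\D(z,\tilde z)\lesssim\rho\qquad\Longrightarrow\qquad h_R(\tilde z)\le\eta^{-C}\rho .
\end{equation}
Let $K_0\le\eta^{-2C_0}$ be as in Lemma \ref{lem:lip}, and put $\rho_1=K_0\rho/\eta$. For $K$ large, $\rho_1\le\eta^3$. Let $t_1\ge0$ be the first time at which the trajectory of $z$ has $y\le\rho_1$ and $|\dot y|\le\eta$. Since $h_R(z)<\e\le\rho$, we have $t_1\le R$. At this time $\dot y^2\lesssim\rho_1$, for otherwise \eqref{near} would give an angle excluded by \eqref{gap}. So $h(\Phi_{t_1}z)\lesssim\rho_1$. Before $t_1$, condition \eqref{trans} holds with parameters $\rho_1$ and $\eta$. Lemma \ref{lem:lip} gives $\D(\Phi_{t_1}z,\Phi_{t_1}\tilde z)\le\rho_1$, which proves \eqref{thick}.

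Let $\lambda=\eta^{-C}\rho$ be the bound in \eqref{thick}, and let $\mathfrak H=\{z:\min_{-1\le t\le R}h(\Phi_tz)\le\lambda\}$. After a time at which $h\le\lambda$, we have $h\lesssim\lambda$ for a further time $\sqrt\lambda$. The set $\{h\le C\lambda\}$ has measure $O(\lambda^{3/2})$. Since the flow preserves measure,
\begin{equation}\label{H}
|\mathfrak H|\lesssim R\lambda\le\eta^{-C}\rho .
\end{equation}

\textit{Step 3. Tubes.} Let $(x,\omega)\in\mathfrak G$. If $y(x)>\eta$, put $(x^*,\omega^*)=(x,\omega)$. If $y(x)<\rho$, write $x=p-y\n(p)$ and put $x^*=p-2\rho\n(p)$. In this case let $\omega^*$ be whichever of $\omega,R_p\omega$ points away from the wall, and discard the directions with $|\n(p)\cdot\omega|<\eta$. The discarded set has measure $O(R\eta)$.

Let $\mathfrak G^*$ be the set of the remaining pairs $(x,\omega^*)$, and let $\mathfrak g$ be its $\m\otimes\mathrm d\omega$ measure. Then $\mathfrak G$ has measure at most $2\mathfrak g+CR\eta$. For $(x,\omega)\in\mathfrak G^*$, the tube
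\[
\mathcal T(x,\omega)=\{x^*+e+s\omega:\ |e|\le\rho,\ 0\le s\le c\eta\}
\]
lies in $\Om$, and \eqref{thick} gives $\mathcal T(x,\omega)\times\{\omega\}\subset\mathfrak H$. So the function
\[
\Psi(x',\omega)=\int\mathbf 1_{\mathfrak G^*}(x,\omega)\mathbf 1_{\mathcal T(x,\omega)}(x')\dd\m(x)
\]
is supported in $\mathfrak H$, and $\int\Psi\gtrsim\eta\rho^{d-1}\mathfrak g$. The tubes $\mathcal T(x,\omega)$ and $\mathcal T(\tilde x,\omega)$ meet only for a set of $\omega$ of measure $O(\rho^{d-1}(\rho+|x-\tilde x|)^{1-d})$. By \eqref{energy},
\[
\int\Psi^2\le R^C\rho^{2(d-1)}\rho^{\alpha/5-1}.
\]
The Cauchy--Schwarz inequality and \eqref{H} now give $\mathfrak g\le\eta^{-C}\rho^{\alpha/10}$. This is at most $\eta$ if $K\ge10(C+1)/\alpha$.
\end{proof}

\section{Modulus of continuity via Duhamel iteration}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
Constants may now depend on $A,\theta,T$ and $F_0$, except that the exponent in $N^C$ depends only on $\Om$.

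\textit{Step 1. Continuity.} If $F$ is continuous, Gaussian-bounded and satisfies \eqref{spec}, then so is $Q(F,F)$. By \eqref{full}, the contraction of Section \ref{sec:coll} therefore preserves this class. By uniqueness, our solution is continuous on a short interval, after a change on a null set. It then satisfies \eqref{gauss} everywhere on that interval, so we can restart with the same time step. Thus $F$ is continuous on $[0,T]$, and \eqref{spec} and \eqref{mild} hold at every point.

\textit{Step 2. One flight.} For $z=(x,v)$ and $\tilde z=(\tilde x,\tilde v)$ with $|v-\tilde v|\le1$, put
\[
\Delta(t,z,\tilde z)=\frac{|F(t,z)-F(t,\tilde z)|}{\varpi(v)}\lesssim e^{-\theta|v|^2/4}.
\]
Let $N$ be large and $|v|\le N$. Write $(X,V)(\tau)=\Phi_{-\tau}z$, $(\tilde X,\tilde V)(\tau)=\Phi_{-\tau}\tilde z$, and
\[
r(t,z,\tilde z)=\min\Big\{1,\ \sup_{0\le\tau\le t}\D(\Phi_{-\tau}z,\Phi_{-\tau}\tilde z)\Big\}.
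\]
As a function of $s=t-\tau$, the difference $G=F(s,X,V)-F(s,\tilde X,\tilde V)$ solves
\[
\frac{\mathrm dG}{\mathrm ds}+\nu[F](X,V)G=Q_+(F,F)(X,V)-Q_+(F,F)(\tilde X,\tilde V)-F(\tilde X,\tilde V)\big(\nu[F](X,V)-\nu[F](\tilde X,\tilde V)\big).
\]
Here $\nu[F]\ge0$. On the right we insert the point $(\tilde X,V)$. We use \eqref{Q1} for the change of position and \eqref{Q2} for the change of velocity. Integration by parts and \eqref{TV} give
\[
\int_0^t|V-\tilde V|^2\dd\tau\lesssim N^2\,r(t,z,\tilde z).
\]
The initial value of $G$ is controlled by \eqref{alt}, because $F_0$ is H\"older continuous and satisfies \eqref{spec}. We interpolate this bound with \eqref{gauss}. Altogether, for every $\beta>0$ which is small enough in terms of $\beta_0$,
\begin{multline}\label{step}
\Delta(t,z,\tilde z)\le CN^Cr(t,z,\tilde z)^\beta+Ce^{-\theta N^2/4}\\
+C\int_0^t\int_{|u|\le N}\kk(V(\tau),u)\,\Delta\big(t-\tau,(X(\tau),u),(\tilde X(\tau),u)\big)\dd u\dd\tau .
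\end{multline}

\textit{Step 3. Iteration.} Fix $z_0=(x_0,u_0)$ and $\tilde z_0$ with $|u_0|\le N$ and $|z_0-\tilde z_0|\le\delta$. We write the iterates of \eqref{step} as expectations. Let $\tau_0,\tau_1,\dots$ be independent, with density $Ne^{-N\tau}$. Given $z_i=(x_i,u_i)$ and $\tilde z_i$, define the $i$-th flight by
\[
(x_{i+1},V_i)=\Phi_{-\tau_i}z_i,\qquad(\tilde x_{i+1},\tilde V_i)=\Phi_{-\tau_i}\tilde z_i .
\]
Choose $u_{i+1}$ with density $\kk(V_i,\cdot)$, and put $z_{i+1}=(x_{i+1},u_{i+1})$ and $\tilde z_{i+1}=(\tilde x_{i+1},u_{i+1})$. Let $t_j=t-\tau_0-\dots-\tau_{j-1}$. Let $\mathcal E_j$ be the event that $t_j\ge0$ and $|u_i|\le N$ for all $i\le j$. The remainder after $j$ iterations is $O((CT)^j/j!)$. So \eqref{step} gives
\begin{equation}\label{dyson}
\Delta(t,z_0,\tilde z_0)\lesssim e^{-\theta N^2/4}+N^Ce^{NT}\sum_{j\ge0}\Big(\frac CN\Big)^j\,\mathbb E\big[\mathbf 1_{\mathcal E_j}\,r(t_j,z_j,\tilde z_j)^\beta\big].
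\end{equation}

Take $R=2$ if $\Om$ is bounded, and $R=2+NT$ if it is non-trapping. Put $\omega_i=-\underline u_i/|\underline u_i|$ and $\ell_i=|\underline u_i|\tau_i$. Call the $i$-th flight \emph{good} if $i\ge2$, $\ell_{i-1}\le R$ and $\ell_i\le R$. Define
\[
\Lambda_i=\big(R/h_R(\underline x_i,\omega_i)\big)^{C_2}\qquad\text{if }\ i\ge2,\ \ |u_{i-1}|,|u_i|\le N,\ \ \tau_{i-1}\le T,\ \ \ell_{i-1}\le R,
\]
and $\Lambda_i=1$ otherwise. If $C_2=C_2(\Om)$ is large, then on $\mathcal E_j$ every good flight with $i<j$ satisfies
\[
\min\{1,|x_{i+1}-\tilde x_{i+1}|\}\le\Lambda_i\min\{1,|x_i-\tilde x_i|\}.
\]
Indeed, either the right side is at least $1$, or Lemma \ref{lem:lip} applies with $\rho=\eta=h_R/2$.

For the other flights, and for the last flight of duration $t_j$, we use \eqref{full}. On $\mathcal E_j$ the total length is at most $NT$. So there are at most $3+NT$ such flights in the bounded case, and at most three in the non-trapping case. Their exponents are at most $\frac12$, so their constants combine to $CN^C$. We conclude that, on $\mathcal E_j$,
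\begin{equation}\label{rj}
r(t_j,z_j,\tilde z_j)\le CN^C\delta^{\alpha_N}\prod_{i<j}\Lambda_i,\qquad
\alpha_N=\begin{cases}e^{-CN}&\text{if $\Om$ is bounded},\\ \alpha^6&\text{if $\Om$ is non-trapping}.\end{cases}
\end{equation}

\textit{Step 4. Moments of $\Lambda_i$.} Condition on the history up to and including $\tau_{i-2}$. This determines $x_{i-1}$, $V_{i-2}$ and $\Lambda_0,\dots,\Lambda_{i-2}$. The conditional density of $(u_{i-1},\tau_{i-1},u_i)$ has $L^2$ norm $O(N^{1/2})$. For a set $\mathcal B\subset\Sp^{d-1}\times[0,R]\times\Sp^{d-1}$, polar coordinates give
\[
\big|\{(u_{i-1},\tau_{i-1},u_i):\ |u_{i-1}|,|u_i|\le N,\ (\omega_{i-1},\ell_{i-1},\omega_i)\in\mathcal B\}\big|\lesssim N^5|\mathcal B|.
\]
We use the Cauchy--Schwarz inequality and Proposition \ref{prop:sticky} at the point $\underline x_{i-1}$. For $\lambda\ge1$, the conditional probability that $\Lambda_i>\lambda$ is then at most $CN^C\lambda^{-2\gamma_1}$, with $\gamma_1=\gamma/(4C_2)$. So the conditional expectation of $\Lambda_i^{\gamma_1}$ is at most $CN^C$.

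Fix $\beta$ small in terms of $\Om$ and $\beta_0$. By Jensen's inequality, the conditional expectation of $\Lambda_i^{2\beta}$ is at most $CN$. Separating even and odd indices, and conditioning successively, we get
\[
\mathbb E\prod_{i<j}\Lambda_i^\beta\le\Big(\mathbb E\prod_{i<j,\ i\text{ even}}\Lambda_i^{2\beta}\Big)^{1/2}\Big(\mathbb E\prod_{i<j,\ i\text{ odd}}\Lambda_i^{2\beta}\Big)^{1/2}\le(CN)^{j/2}.
\]

\textit{Step 5. Conclusion.} For large $N$ the series in \eqref{dyson} converges, and \eqref{rj} gives
\[
|F(t,z_0)-F(t,\tilde z_0)|\lesssim e^{CN}\delta^{\beta\alpha_N}+e^{-\theta N^2/4}.
\]
This also holds when $|u_0|>N$, by \eqref{gauss}. We may assume that $\delta$ is small. If $\Om$ is bounded, take $N=c\log\log\frac1\delta$, with $c$ so small that $\beta\alpha_N\ge(\log\frac1\delta)^{-1/2}$. The second term then dominates and gives the stated modulus. If $\Om$ is non-trapping, take $N^2=\frac4\theta\log\frac1\delta$, which gives $C\delta^{\beta\alpha^6/2}$.

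Finally, \eqref{mild} gives $F(t+\delta,z)=F(t,\Phi_{-\delta}z)+O(\delta)$, and $\D(\Phi_{-\delta}z,z)\le|v|\delta$. For $|v|\le\delta^{-1/4}$ we use \eqref{alt}, \eqref{spec} and the estimate just proved, at distance $C\sqrt\delta$. For larger $|v|$ we use \eqref{gauss}. This gives the estimate in time.
\end{proof}

\section{Loss of H\"older regularity}

\subsection{Periodic grazing orbit}

\begin{lemma}\label{lem:orbit}
Let $\Om$ be as in Theorem \ref{thm2}. There are a unit speed trajectory $\Gamma$ of period $4$, starting at the origin, and a trajectory $\Gamma_1$, such that for $\ell\ge0$ and $j=0,1,\dots$
\[
\D(\Gamma_1(\ell),\Gamma(\ell))\le C\exp(-c2^{\ell/4}),\qquad|\Gamma_1(4j)-\Gamma(0)|\ge\exp(-C_32^j).
\]
\end{lemma}

\begin{proof}
Choose a diameter tangent to the inner ball. Work in the invariant plane which contains this diameter and the centre of the inner ball. The diameter is the $x_1$-axis, the inner disc has radius $r_0$ and lies below it, and they touch at $(-b,0)$ with $0<b<1$. Motion along the diameter has period $4$.

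Describe a nearby line by its height $q$ and its slope $\vartheta$ in the direction of travel. Up to quadratic errors, a flight of length $\ell$ acts by $q\mapsto q+\ell\vartheta$, and a bounce on the unit circle acts by $\vartheta\mapsto\vartheta-2q$.

Suppose that a ray travels to the left along a line which, at $x_1=-b$, has
\begin{equation}\label{cone}
q=-I,\qquad|\vartheta|\le I/b^2,\qquad0<I\le I_*\ll1 .
\end{equation}
It hits the inner circle where the slope of that circle is $\sqrt{2I/r_0}+O(I)$. So at $x_1=-b$ the reflected line has height $O(I)$ and slope $\vartheta_1+O(I)$, with $\vartheta_1=2\sqrt{2I/r_0}$. In units of $\vartheta_1$, the pair $(q,\vartheta)$ then evolves as
\[
(0,1)\to(1-b,\,2b-1)\to(2b(1-b),\,2b-1)\to(3b-1,\,1-4b)\to(-4b^2,\,1-4b).
\]
The four new values are taken after the left bounce, at $x_1=-b$, after the right bounce, and at $x_1=-b$ again. Since $2b(1-b)>0$, the ray passes above the inner disc on its way to the right. Since $|1-4b|<3$, it returns with the first two conditions of \eqref{cone}, and with depth
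\begin{equation}\label{sqrt}
I'=4b^2\vartheta_1+O(I)=8b^2\sqrt{2I/r_0}+O(I).
\end{equation}
During this round the ray stays within $O(\sqrt I)$ of the periodic orbit, and the round takes time $4+O(\sqrt I)$.

Start with $\vartheta=0$ and a very small $I$, and stop at the first return with depth greater than $I_*$. Let $I_j$ be the depth $j$ rounds before the stop. By \eqref{sqrt}, $I_{j+1}$ is comparable to $I_j^2$. So $c2^j\le\log(1/I_j)\le C2^j$, uniformly in the starting depth. Let the starting depth tend to zero, pass to a convergent subsequence, and reverse time. This gives $\Gamma_1$. The errors in the durations of the rounds are summable at a doubly exponential rate. So we can choose the origins of time on $\Gamma_1$ and $\Gamma$ to obtain the first estimate. The second holds because the line through $\Gamma_1(4j)$ differs from the axis by at least $cI_{j+j_0}$, for a fixed $j_0$.
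\end{proof}

\subsection{Thin perturbations and the nonlinear equation}

\begin{lemma}\label{lem:shell}
Let $F,\tilde F$ be solutions satisfying \eqref{gauss} on $[0,T]$. Suppose that $\psi=\tilde F_0-F_0$ is supported in $\big||v|-k\big|\le r$, where $k\ge1$ and $kr\le1$. Then, for $\big||v|-k\big|\le r$,
\[
\big|(\tilde F-F)(t,z)-\Theta(t,z)\psi(\Phi_{-t}z)\big|\le Ck\sqrt r\,\|\psi\|_\infty,\qquad e^{-Ck}\le\Theta(t,z)\le1,
\]
with $C=C(A,\theta,T)$. This holds almost everywhere in any smooth domain, and everywhere in the setting of Theorem \ref{thm1}.
\end{lemma}

\begin{proof}
The difference $G=\tilde F-F$ solves
\[
\p_tG+v\cdot\nabla_xG+\nu[\tilde F]G=Q_+(F+\tilde F,G)-F\nu[G].
\]
Let $\Theta=\exp(-\int_0^t\nu[\tilde F])$, integrated along the trajectory. Put $G_0=\Theta\,\psi\circ\Phi_{-t}$ and $G_1=G-G_0$. Speed is conserved, so $G_0$ is supported in the same shell as $\psi$. This shell has volume $O(k^2r)$, and $\varpi$ is comparable to $e^{-\theta k^2/2}$ on it. By \eqref{Q1} and the $L^2$ bound for $\kk$,
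\[
\|G_1(t)/\varpi\|_\infty\le C\int_0^t\Big(k\sqrt r\,e^{\theta k^2/2}\|\psi\|_\infty+\|G_1(s)/\varpi\|_\infty\Big)\dd s .
\]
Gronwall's inequality finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
\textit{Step 1. Initial data.} Write $\Gamma_1(4j)=(x_j,\omega_j)$ and $\Gamma(0)=(0,\omega_\infty)$. If $d=2$, we regard these as points with zero axial components. Fix $x_*\in\Om\setminus\{0\}$. After dropping finitely many rounds of $\Gamma_1$, all $x_j$ are close to $0$. Let $\chi$ be a smooth function on $\R^d$ or $\R^3$, supported in the unit ball, with $0\le\chi\le1=\chi(0)$. For $k\ge1$ and $j\ge0$ put
\[
r_{kj}=\exp(-k^2-C_42^j),\qquad
\psi_{kj}=\e_0r_{kj}^{M+2}\Big[\chi\Big(\frac{\underline x-x_j}{r_{kj}}\Big)-\chi\Big(\frac{\underline x-x_*}{r_{kj}}\Big)\Big]\chi\Big(\frac{v-k\omega_j}{r_{kj}}\Big).
\]
If $C_4>C_3$ is large, all these functions vanish in a fixed neighbourhood of $\p U$, and
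\[
\psi_{kj}(x_j,k\omega_j)=\|\psi_{kj}\|_\infty=\e_0r_{kj}^{M+2},\qquad\psi_{kj}(0,k\omega_\infty)=0.
\]
Let the $\lambda_{kj}$ be independent and uniform on $[0,1]$, and put $F_0^\lambda=\mu+\sum_{k,j}\lambda_{kj}\psi_{kj}$. For small $\e_0$ these data are nonnegative and obey the required $C^M$ bound. Their solutions $F^\lambda$ satisfy \eqref{gauss} on a common interval $[0,T]$, with common constants.

If $d=2$, we may take any $T$, by \cite[Theorem 1]{KL2}. That theorem concerns a periodic cylinder over a bounded analytic cross section, which here has no rotational symmetry. If $F_0=\mu+\sqrt\mu f_0\ge0$ has the mass and energy of $\mu$, and $\|\langle v\rangle^3f_0\|_\infty$ is small, it gives a global solution $\mu+\sqrt\mu f\ge0$ with $\sup_t\|\langle v\rangle^3f(t)\|_\infty\lesssim\|\langle v\rangle^3f_0\|_\infty$. It applies because $\int_U\psi_{kj}\dd x=0$ for every $v$.

\textit{Step 2. No cancellation.} Fix $t\in(0,T)$, and put
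\[
G_{kj}(t,\lambda)=F^\lambda\big(t,\Phi_t(x_j,k\omega_j)\big)-F^\lambda\big(t,\Phi_t(0,k\omega_\infty)\big).
\]
For all but finitely many $(k,j)$ we have $k\sqrt{r_{kj}}\ll e^{-Ck}$. If $\lambda$ and $\tilde\lambda$ differ only in the entry $(k,j)$, Lemma \ref{lem:shell} then gives
\[
|G_{kj}(t,\lambda)-G_{kj}(t,\tilde\lambda)|\ge\tfrac12e^{-Ck}\e_0r_{kj}^{M+2}|\lambda_{kj}-\tilde\lambda_{kj}|.
\]
So the probability that $|G_{kj}|<\e_0r_{kj}^{M+3}$ is at most $4e^{Ck}r_{kj}$, which is summable. By the Borel--Cantelli lemma and Fubini's theorem, almost every $\lambda$ has the following property: for almost every $t$,
\begin{equation}\label{low}
|G_{kj}(t,\lambda)|\ge\e_0\exp\big(-(M+3)(k^2+C_42^j)\big)\quad\text{for all but finitely many }(k,j).
\end{equation}
Fix such a $\lambda$. If $d=2$, choose it so that this holds for every integer $T$.

\textit{Step 3. Conclusion.} By Lemma \ref{lem:orbit}, the two points compared in $G_{kj}$ are at $\D$-distance at most
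\begin{equation}\label{dist}
Ck\exp(-c2^{j+kt/4}).
\end{equation}
For (i), take $j=0$ and the least $k$ such that $k^3\exp(-c2^{kt/4})\le\delta$. For small $\delta$ this $k$ is large, and $k\le C_t\log\log\frac1\delta$. Then \eqref{low}, \eqref{dist}, \eqref{alt} and \eqref{spec} give the lower bound.

For (ii), fix $k$ and let $j\to\infty$. For almost every $t$, the point $\Phi_t(0,k\omega_\infty)$ lies in $U\times\R^3$, and $\D$ is the Euclidean distance near it. If $F(t)$ is $C^{0,\alpha}$ near this point, then \eqref{low} and \eqref{dist} force $\alpha c2^{kt/4}\le(M+3)C_4$.
\end{proof}

\section{Appendix: Example of an interior discontinuity}

We use a ray with two different continuations through an infinitely flat point. Such rays were found by Taylor \cite{Tay}, and trajectories with infinitely many bounces in finite time are studied by Halpern \cite{Hal}. We include a direct construction.

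\begin{proof}[\textbf{Proof of Theorem \ref{thm3}}]
\textit{Step 1. The domain.} For large $n$, take points $p_n\to0$ with first coordinate $s_n=1/n$, such that the chord from $p_{n+1}$ to $p_n$ has inclination $\vartheta_n=e^{-n}$. This polygon is a billiard trajectory above a strictly convex graph $x_2=\varphi(x_1)$, provided that the graph passes through each $p_n$ with slope $b_n=\tan\frac12(\vartheta_n+\vartheta_{n-1})$. If $\varphi(0)=\varphi'(0)=0$, this requirement reads
\[
\int_{s_{n+1}}^{s_n}\varphi''(s)\dd s=b_n-b_{n+1},\qquad\int_{s_{n+1}}^{s_n}\frac{s_n-s}{s_n-s_{n+1}}\varphi''(s)\dd s=\tan\vartheta_n-b_{n+1}.
\]
Both right sides are comparable to $e^{-n}$, and the ratio of the second to the first tends to $1/(e+1)$.

On $[s_{n+1},s_n]$, let $\varphi''$ be $e^{-1/s^2}$ plus a rescaled copy of a fixed nonnegative even bump, of width $(s_n-s_{n+1})/10$. The two conditions determine its mass and its centre. For large $n$ the mass is positive and the support lies inside the interval. Each derivative of $\varphi''$ is $O(n^Ce^{-n})$ there. So $\varphi$ is smooth and flat at $0$, with $\varphi''>0$ to the right of $0$.

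For small $s<0$ put $\varphi(s)=-e^{1/s}$, which is strictly concave. Let $\Om$ be a bounded smooth domain which coincides with $\{x_2>\varphi(x_1)\}$ near the origin.

\textit{Step 2. Two limits.} The polygon and the convex boundary arc both reach the origin with direction $-e_1$. Fix a small $\ell>0$, and let $z_1$ and $z_2$ be the phase points on these two curves at length $\ell$ before the origin. We choose $\ell$ so that $z_1$ is not a vertex. Put $z_*=((-\ell,0),-e_1)$, which is an interior point.

We claim that, for $i=1,2$, there are regular trajectories of length $2\ell$ which start arbitrarily close to $z_i$ and end arbitrarily close to $z_*$. Fix a small $s>0$. A regular trajectory which starts close enough to $z_i$ follows the corresponding curve for length $\ell-s$. For $i=1$ this holds because there are finitely many bounces, all transversal. For $i=2$ it follows from \eqref{ode} and $|\dot E|=|\dot g|y\le C_sE$, since $g$ is bounded below on this part of the arc.

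By \eqref{time}, the trajectory then crosses $x_1=0$ within $O(s)$ of the phase point $(0,-e_1)$. Over the concave arc it bounces at most once. That arc lies strictly below the $x_1$-axis, so the position and the angle of this bounce tend to zero with $s$. This proves the claim.

\textit{Step 3. The solution.} Take a small $t\le2\ell$, and put $k=2\ell/t$. Let $\psi\ge0$ be a small smooth bump of radius $r$, independent of the axial position, with its maximum at the point $z_1$ rescaled to speed $k$. For small $r$ it vanishes near the boundary. Apply Lemma \ref{lem:shell} to $\mu$ and to the solution $F$ with $F_0=\mu+\psi$.

Consider any neighbourhood of $(t,z_*)$, with $z_*$ rescaled to speed $k$. Regularity is an open condition. So, by Step 2, this neighbourhood contains two open sets on which, almost everywhere,
\[
F-\mu\ge\big(\tfrac12e^{-Ck}-Ck\sqrt r\big)\|\psi\|_\infty\qquad\text{and}\qquad|F-\mu|\le Ck\sqrt r\,\|\psi\|_\infty,
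\]
respectively. For small $r$, no continuous function has this property.
\end{proof}

\end{document}
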